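\documentclass[smallextended]{svjour3}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\one}{\mathbf{1}}

\title{Polynomial complexity of Dikin's affine scaling method by backward step control}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
We prove that Dikin's affine scaling method, with its original search direction and without centering steps, is a polynomial algorithm if its steps are short enough. For any $\nu$-self-concordant barrier and any starting point near the central path, it reduces the optimality gap by a factor $\varepsilon$ in $O(\nu\log^2(1/\varepsilon))$ iterations of constant length. The bound remains polynomial for most starting points in a bounded feasible set. Linear programs in $n$ variables and of bit size $L$ are solved in $O(nL^2)$ iterations. A semidefinite example shows that no choice of step sizes improves the dependence on $\nu$. The proof treats each step as an exact step along a Newton path from a perturbed point and bounds the accumulated effect of these backward errors.
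\keywords{Affine scaling \and interior point methods \and backward step control \and self-concordant barriers}
\subclass{90C05 \and 90C22 \and 90C51 \and 90C60}
\end{abstract}

\section{Introduction}

Let $Q\subset\R^d$ be a closed convex set that contains no line and has nonempty interior $D$. Let $\phi:D\to\R$ be a $\nu$-self-concordant barrier for $Q$ with $\nu\ge1$ \cite{NN94}. It defines at every $x\in D$ the norm $\norm{v}_x=\ip{\phi''(x)v,v}^{1/2}$ with dual norm $\norm{\cdot}_x^*$. We want to solve
\begin{equation}\label{eq:P}
 \min_{x\in Q}\ \ip{c,x}
\end{equation}
by the \emph{affine scaling method}: Starting from $x_0\in D$, iterate
\begin{equation}\label{eq:AS}
 x_{k+1}=x_k-t_k\,\phi''(x_k)^{-1}c\qquad\text{with } t_k>0 .
\end{equation}
We call $\alpha_k=\norm{x_{k+1}-x_k}_{x_k}=t_k\norm{c}^*_{x_k}$ the \emph{step length}. For the polyhedron $Q=\{x\ge0\mid Ax=b\}$, regarded within its affine hull, and $\phi(x)=-\sum_i\log x_i$, this is the method that Dikin proposed in 1967 \cite{Dikin}. It is the explicit Euler method for
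\begin{equation}\label{eq:flow}
 \dot x(t)=-\phi''(x(t))^{-1}c,\qquad\text{or equivalently}\qquad \phi'(x(t))=\phi'(x_0)-tc .
\end{equation}
The trajectories are thus straight lines in gradient coordinates \cite{BL}. Up to a change of time, the piece $t\in[0,T)$ is the Newton path from $x_0$ for the function $F(x)=\phi'(x)-\phi'(x_0)+Tc$.

The method was rediscovered as a simplification of Karmarkar's algorithm \cite{Barnes,VMF} and performed well in early implementations \cite{ARVK}. On linear programs it converges without nondegeneracy assumptions for very small steps \cite{TL}, and for steps of up to two thirds of the distance to the boundary \cite{TM}. It can fail for the fraction $0.999$ \cite{Masc}, and it can fail on semidefinite programs \cite{Mura}.

Whether \eqref{eq:AS} yields a polynomial algorithm is an old question. Megiddo and Shub \cite{MS} found trajectories that start close to the boundary and pass near all vertices of a Klee--Minty cube, and the answer has long been expected to be negative (see the account in \cite{RS}). The known polynomial relatives all change the method. They insert centering steps \cite{BCJ}, use primal-dual directions \cite{MAR,JRT}, or replace Dikin's ellipsoid by a cone \cite{RS}. The closest to our result is that of Monteiro, Adler, and Resende \cite{MAR}, who obtain $O(nL^2)$ iterations for primal-dual affine scaling by keeping the steps so short that the deviation from the central path stays small. Their analysis follows the products of primal and dual variables. The iteration \eqref{eq:AS} has no dual iterate, and we know of no polynomial bound for it under any step size rule.

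Our approach comes from Potschka's backward step control for Newton-type methods \cite{Pot16,Pot}. There, an explicit step is accepted if an implicit step reaches the same point from a start that is perturbed by at most $H$. Steps then have length of order $\sqrt H$, a path of finite arclength is traversed in $O(1/\sqrt H)$ steps, and the perturbations add up to only $O(\sqrt H)$. In \cite{Pot} their effect is estimated with Gronwall's inequality, whose constant is exponential in the time horizon. We replace this estimate by one that loses only a factor of order $\nu$ for well-centered starting points. It rests on an identity of the three-point type known from Bregman proximal methods \cite{CT}, where summable errors were studied in \cite{Eck}. Our arclength estimate is related to those for primal central paths in \cite{NN08}.

\paragraph{Contributions}
Let $x^*$ solve \eqref{eq:P} and put $\Gamma=2\nu+\ip{\phi'(x_0),x_0-x^*}$. We prove that $K\ge96\,\Gamma\log^2(2/\varepsilon)$ iterations of \eqref{eq:AS} with the constant step length $1/(4\sqrt K)$ reduce the optimality gap by the factor $\varepsilon$. The number $\Gamma$ is $O(\nu)$ near the central path and for the usual artificial starting point of linear programming. This gives a polynomial algorithm with $O(nL^2)$ iterations. The linear dependence on $\nu$ is optimal for general barriers. We also obtain polynomial bounds for random starting points and for steps that cover a small fixed fraction of the distance to the boundary. A power series variant for linear programs needs only $O(\sqrt nL)$ iterations. Our results do not cover large fractions such as $2/3$.

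\paragraph{Overview}
Section~\ref{sec:conv} contains the assumptions, the backward error analysis, the main theorem, and the lower bound. In section~\ref{sec:design}, we turn to starting points and further step size rules. Section~\ref{sec:LP} treats linear programming.

\paragraph{Notation}
We write $g_k=\ip{c,x_k-x^*}$ for the gap and $T_k=t_0+\dots+t_{k-1}$ for the elapsed time, with $T_0=0$. Logarithms are natural, $\one$ is the vector of ones, and $\varepsilon\in(0,\frac12]$. We count iterations in exact arithmetic.

\section{Convergence analysis}\label{sec:conv}

\subsection{Discussion of assumptions}

We use three standard properties of self-concordant barriers \cite[Thms.~4.1.5--4.1.7, 4.2.4]{Nes}. Let $x\in D$ and $r=\norm{y-x}_x$. If $r<1$, then $y\in D$ and
\begin{equation}\label{eq:S1}
 (1-r)^2\phi''(x)\preceq\phi''(y)\preceq(1-r)^{-2}\phi''(x).
\end{equation}
Without restriction on $r$, we have
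\begin{align}
 \ip{\phi'(y)-\phi'(x),y-x}&\ge \frac{r^2}{1+r} &&\text{for all } y\in D,\label{eq:S2}\\
 \ip{\phi'(x),y-x}&\le\nu &&\text{for all } y\in Q.\label{eq:S3}
\end{align}

\begin{definition}
The \emph{offset} of $y\in Q$ from $x\in D$ is $\psi(x,y)=\nu+\ip{\phi'(x),x-y}$.
\end{definition}

The offset is affine in $y$, nonnegative by \eqref{eq:S3}, and satisfies $\psi(x,x)=\nu$. It equals $\sum_iy_i/x_i$ for linear programs and $\operatorname{tr}(X^{-1}Y)$ for semidefinite programs. In this notation,
\[
 \Gamma=\nu+\psi(x_0,x^*).
\]

The analysis applies to arbitrary points $x_0,\dots,x_K\in D$ and numbers $t_0,\dots,t_{K-1}>0$, whether or not they come from \eqref{eq:AS}.

\begin{definition}\label{def:be}
The \emph{backward error} of step $k$ and its \emph{size} are
\[
 e_k=\phi'(x_{k+1})+t_kc-\phi'(x_k),\qquad
 h_k=\sup_{y\in Q}\frac{|\ip{e_k,y-x_k}|}{\psi(x_k,y)+3\nu}.
\]
\end{definition}

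We work with the following assumptions, of which A1 is in force throughout.
\begin{enumerate}
\item[A1.] We have $c\ne0$, and \eqref{eq:P} has a solution $x^*$.
\item[A2.] For all $k<K$, we have $\ip{c,x_{k+1}}\le\ip{c,x_k}$ and $2x_{k+1}-x_k\in Q$.
\item[A3.] The sizes of the backward errors satisfy $\sum_{k<K}h_k\le\frac18$.
\end{enumerate}
By A1, all gaps $g_k$ are positive. We need neither bounded level sets nor uniqueness or nondegeneracy of $x^*$. Assumption A2 says that a step covers at most half the distance to the boundary, which implies
\begin{equation}\label{eq:half}
 \tfrac12 g_k\le g_{k+1}\le g_k .
\end{equation}
It holds for \eqref{eq:AS} whenever $\alpha_k\le\frac12$. Assumption A3 is the one that the step size rule has to enforce.

\subsection{Backward step control}

In gradient coordinates the flow \eqref{eq:flow} is a translation, so an implicit Euler step in these coordinates follows it exactly. Such a step of size $t_k$ ends at $x_{k+1}$ if it starts from the gradient
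\[
 \phi'(x_{k+1})+t_kc=\phi'(x_k)+e_k .
\]
Hence $e_k$ is the perturbation of the starting point that makes the explicit step exact. In analogy with \cite{Pot}, we fix $H>0$, regard $e_k$ and $\alpha_k$ as functions of the step size $t$ in \eqref{eq:AS}, and choose
\begin{equation}\tag{BSC}\label{eq:BSC}
 t_k=\min\bigl\{t>0\bigm|\norm{e_k(t)}^*_{x_k}=H\ \text{ or }\ \alpha_k(t)=\tfrac12\bigr\}.
\end{equation}

\subsection{Step size bounds}

\begin{lemma}\label{lem:radius}
For $x\in D$ and $y\in Q$, we have $\norm{y-x}_x\le\psi(x,y)+3\nu$. In particular, $h_k\le\norm{e_k}^*_{x_k}$.
\end{lemma}
\begin{proof}
Let $r=\norm{y-x}_x$ and $z=\frac12(x+y)\in D$. From \eqref{eq:S2} and \eqref{eq:S3}, we get
\[
 r-2\le\frac{r^2}{2+r}\le\ip{\phi'(z)-\phi'(x),y-x}
 =2\ip{\phi'(z),y-z}+\psi(x,y)-\nu\le\psi(x,y)+\nu .
\]
The claim follows because $\nu\ge1$. \qed
\end{proof}

\begin{lemma}\label{lem:step}
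A step of \eqref{eq:AS} with $\alpha_k<1$ satisfies $h_k\le\norm{e_k}^*_{x_k}\le\alpha_k^2/(1-\alpha_k)$.
\end{lemma}
\begin{proof}
With $v=x_{k+1}-x_k$, we have $t_kc=-\phi''(x_k)v$ and therefore
\[
 e_k=\int_0^1\bigl[\phi''(x_k+sv)-\phi''(x_k)\bigr]v\,\mathrm ds .
\]
By \eqref{eq:S1}, its dual norm is at most $\alpha_k\int_0^1[(1-s\alpha_k)^{-2}-1]\,\mathrm ds=\alpha_k^2/(1-\alpha_k)$. \qed
\end{proof}

\subsection{Propagation of backward errors}

The size $h_k$ is measured at $x_k$, but the error $e_k$ stays in the gradient forever, and the local norms change by exponential factors along the way. The next lemma shows that this does no harm. An old error is only ever paired with points of lower cost, and the offsets of these points remain bounded.

\begin{lemma}\label{lem:prop}
Let A2 and A3 hold. Let $y\in Q$ satisfy $\ip{c,y}\le\ip{c,x_K}$, and put $G=\nu+\psi(x_0,y)$. Then, for all $k\le K$,
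\[
 T_k\ip{c,x_k-y}\le\tfrac72G\qquad\text{and}\qquad\norm{y-x_k}_{x_k}\le10\,G .
\]
\end{lemma}
\begin{proof}
Summing the backward errors gives
\[
 \phi'(x_k)+T_kc=\phi'(x_0)+\sum_{j<k}e_j .
\]
We pair this equation with $x_k-z$ for $z\in Q$ and use $\ip{\phi'(x_0),x_k-z}=\psi(x_0,z)-\psi(x_0,x_k)$. The result is
\begin{equation}\label{eq:id}
 \psi(x_k,z)+\psi(x_0,x_k)+T_k\ip{c,x_k-z}=\nu+\psi(x_0,z)+\sum_{j<k}\ip{e_j,x_k-z}.
\end{equation}
Let $Z_k=\{x_k,\dots,x_K,y\}$ and define the finite number
\[
 R=\max\{\psi(x_k,z)+3\nu\mid 0\le k\le K,\ z\in Z_k\}.
\]
For $z\in Z_k$, all three terms on the left of \eqref{eq:id} are nonnegative by \eqref{eq:S3} and A2. For $j<k$, both $x_k$ and $z$ belong to $Z_j$, so Definition~\ref{def:be} yields
\[
 |\ip{e_j,x_k-z}|\le|\ip{e_j,x_k-x_j}|+|\ip{e_j,z-x_j}|\le2h_jR .
\]
By A3, the sum in \eqref{eq:id} is thus at most $R/4$.

We first take $z=y$ and obtain, for every $k\le K$,
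\begin{equation}\label{eq:first}
 \psi(x_k,y)+\psi(x_0,x_k)+T_k\ip{c,x_k-y}\le G+R/4 .
\end{equation}
We then take $z=x_l$ with $k\le l\le K$ and bound $\psi(x_0,x_l)$ by \eqref{eq:first}. This gives
\[
 \psi(x_k,x_l)\le\nu+\psi(x_0,x_l)+R/4\le\nu+G+R/2 .
\]
Together, the two estimates show $R\le4\nu+G+R/2$. Since $\nu\le G$, it follows that $R\le10\,G$. The first assertion now follows from \eqref{eq:first}, and the second from Lemma~\ref{lem:radius}. \qed
\end{proof}

\subsection{Arclength of the discrete path}

We measure step $k$ by $\sigma_k=\sqrt{t_k(g_k-g_{k+1})}$. For the iteration \eqref{eq:AS}, we have $g_k-g_{k+1}=t_k(\norm{c}^*_{x_k})^2$, so that $\sigma_k=\alpha_k$.

\begin{theorem}\label{thm:arc}
If A1, A2, and A3 hold, then
\[
 g_K\le2g_0\exp\Bigl(-\frac1{\sqrt{6\Gamma}}\sum_{k<K}\sigma_k\Bigr).
\]
\end{theorem}
\begin{proof}
Let $\Lambda=\log(g_0/g_K)$. Lemma~\ref{lem:prop} with $y=x^*$ gives $T_kg_k\le\frac72\Gamma$ for all $k\le K$. Summation by parts and the inequality $(g_k-g_{k+1})/g_k\le\log(g_k/g_{k+1})$ yield
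\[
 \sum_{k<K}t_kg_{k+1}=T_Kg_K+\sum_{k<K}T_k(g_k-g_{k+1})\le\tfrac72\Gamma(1+\Lambda).
\]
Since $q-1\le\log q/\log2$ for $q\in[1,2]$, we obtain from \eqref{eq:half} that
\[
 \sum_{k<K}\frac{g_k-g_{k+1}}{g_{k+1}}\le\frac{\Lambda}{\log2}.
\]
The Cauchy--Schwarz inequality combines these bounds to
\[
 \Bigl(\sum_{k<K}\sigma_k\Bigr)^2\le\frac{7\,\Gamma}{2\log2}\,\Lambda(1+\Lambda)\le6\Gamma\bigl(\Lambda+\tfrac12\bigr)^2 .
\]
Solving for $\Lambda$ and using $\exp(\frac12)<2$ finishes the proof. \qed
\end{proof}

\subsection{Global convergence}

The arclength grows linearly in the step length, whereas the backward errors grow quadratically. Balancing the two gives our main result.

\begin{theorem}\label{thm:main}
Let A1 hold, let $x_0\in D$ be arbitrary, and let $K\ge1$. Run $K$ iterations of \eqref{eq:AS}, either with the constant step length $\alpha_k=1/(4\sqrt K)$ or with \eqref{eq:BSC} and $H=1/(8K)$. Then all iterates lie in $D$ and
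\[
 g_K\le2g_0\exp\Bigl(-\sqrt{\frac{K}{96\,\Gamma}}\,\Bigr).
\]
In particular, $g_K\le\varepsilon g_0$ if $K\ge96\,\Gamma\log^2(2/\varepsilon)$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:step}, every step of length at most $1/(4\sqrt K)$ has $\norm{e_k}^*_{x_k}\le1/(12K)<H$. Both rules therefore produce steps with
\[
 \frac1{4\sqrt K}\le\alpha_k\le\frac12\qquad\text{and}\qquad h_k\le\frac1{8K}.
\]
Hence the iterates stay in $D$, assumptions A2 and A3 hold, and $\sum_{k<K}\sigma_k\ge\sqrt K/4$. Theorem~\ref{thm:arc} gives the claim. \qed
\end{proof}

Neither rule requires knowledge of $\Gamma$ or $\nu$. The only parameter is the iteration budget $K$.

\subsection{Limits of the method}

Path-following methods need $O(\sqrt\nu)$ iterations to halve the gap \cite{NN94}. The next example shows that \eqref{eq:AS} cannot match this, and that short steps are necessary. It uses the effect behind the example of Muramatsu \cite{Mura}, in which the iterates get caught at a curved boundary.

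\begin{theorem}\label{thm:lower}
For every integer $\nu\ge4$, there is a semidefinite program of order $\nu$ on which \eqref{eq:AS}, started at the analytic center, has the following properties.
\begin{enumerate}
\item For any step sizes that keep the iterates in $D$, halving the gap takes at least $\nu/8$ iterations.
\item If $\alpha_k\ge23/\sqrt\nu$ for all $k$, then the gap is never halved.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $m=\nu-2$. We maximize $p$ over the half disc $p^2+q^2\le1$, $q\ge0$, with the barrier
\[
 \phi(p,q)=-\log\tau-m\log q,\qquad\tau=1-p^2-q^2 .
\]
This is the log-determinant barrier of a block diagonal matrix with one block $\bigl(\begin{smallmatrix}1+p&q\\q&1-p\end{smallmatrix}\bigr)$ and $m$ scalar blocks $q$. The analytic center has $p_0=0$ and $\tau_0=2/\nu$, and the gap is $g_k=1-p_k$. At $x=(p,q)$,
\[
 \phi''(x)=\frac2\tau I+\frac4{\tau^2}xx^{\mathsf T}+\frac m{q^2}\begin{pmatrix}0&0\\0&1\end{pmatrix}.
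\]
The step from $x$ is a positive multiple of $(\phi_{qq},-\phi_{pq})$. Its inner product with $x$ is a positive multiple of $p\,(2/\tau+m/q^2)$, which is nonnegative because $p_k$ increases from zero. With $\Delta_k=p_{k+1}-p_k$, we conclude that
\begin{equation}\label{eq:tau}
 \tau_{k+1}\le\tau_k-\Delta_k^2 .
\end{equation}
Thus $p_K^2\le K\sum_{k<K}\Delta_k^2\le2K/\nu$, which proves the first statement.

For the second, consider an iterate with $p\le\frac12$. Since $\tau\le2/\nu\le\frac12$, we have $q\ge\frac12$. The vector $v=(q,-p)$ satisfies $\norm{v}_x^2\le2/\tau+m\le4/\tau$, and hence $\norm{c}_x^*\ge q/\norm{v}_x\ge\sqrt\tau/4$. It follows that $\Delta_k\ge\alpha_k\sqrt{\tau_k}/4$, and \eqref{eq:tau} yields
\[
 \sqrt{\tau_k}-\sqrt{\tau_{k+1}}\ge\frac{\Delta_k^2}{2\sqrt{\tau_k}}\ge\frac{\alpha_k\Delta_k}8 .
\]
If $p_0,\dots,p_k\le\frac12$, summation gives $p_{k+1}\le8\sqrt{\nu\tau_0}/23<\frac12$. The statement follows by induction. \qed
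\end{proof}

In this example $\Gamma=2\nu$. Both the number of iterations and the step length in Theorem~\ref{thm:main} thus have the best possible order in $\nu$.

\section{Design of affine scaling methods}\label{sec:design}

To apply Theorem~\ref{thm:arc}, we need a starting point with small $\Gamma$ and a step size rule that guarantees A3. We give further choices for both.

\subsection{Starting points}

\begin{lemma}\label{lem:start}
\begin{enumerate}
\item If $\norm{\phi'(x_0)+Tc}^*_{x_0}\le\frac12$ for some $T\ge0$, then $\psi(x_0,y)\le5\nu$ for all $y\in Q$ with $\ip{c,y}\le\ip{c,x_0}$. In particular, $\Gamma\le6\nu$.
\item If $Q$ is bounded, $x_0$ is uniformly distributed in $Q$, and $\beta\in(0,1)$, then $\Gamma\le\nu(1+d/\beta)$ with probability at least $1-\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the first case, Lemma~\ref{lem:radius} gives
\[
 \psi(x_0,y)\le\nu+\ip{\phi'(x_0)+Tc,x_0-y}\le\nu+\tfrac12\bigl(\psi(x_0,y)+3\nu\bigr).
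\]
In the second case, let $s=\beta/d$. The subset $sx^*+(1-s)Q$ of $Q$ has relative volume $(1-s)^d\ge1-\beta$. If $x_0=sx^*+(1-s)z$ with $z\in Q$, then
\[
 \nu=\psi(x_0,x_0)=s\,\psi(x_0,x^*)+(1-s)\,\psi(x_0,z)\ge s\,\psi(x_0,x^*).\quad\qed
\]
\end{proof}

On a bounded feasible set, starting points that force exponentially many short steps, as suggested by \cite{MS}, can therefore fill only an exponentially small part of the volume.

\subsection{Step lengths without an iteration budget}

\begin{corollary}
Let $\alpha_k=1/(6\sqrt{k+2}\,\log(k+2))$. Then, for every $K\ge1$,
\[
 g_K\le2g_0\exp\Bigl(-\frac{K}{6\sqrt{6\Gamma(K+1)}\,\log(K+1)}\Bigr).
\]
More generally, $g_k\to0$ from every $x_0\in D$ whenever $\alpha_k<1$, $\sum_k\alpha_k=\infty$, and $\sum_k\alpha_k^2<\infty$.
\end{corollary}
\begin{proof}
We have $\alpha_k\le\frac15$ and $\sum_{j\ge2}1/(j\log^2j)\le\frac52$. Lemma~\ref{lem:step} gives $\sum_kh_k\le\frac54\cdot\frac5{72}<\frac18$. Theorem~\ref{thm:arc} then applies with $\sum_{k<K}\alpha_k\ge K\alpha_{K-1}$. In the general case, A2 and A3 hold from some iterate on, and we take that iterate as the starting point. \qed
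\end{proof}

\subsection{A fixed fraction of the distance to the boundary}

The version of the method in \cite{VMF} follows the direction \eqref{eq:AS} to the boundary point $y_k$ and sets $x_{k+1}=x_k+\lambda(y_k-x_k)$. The point $y_k$ exists by A1.

\begin{theorem}
Let $x_0$ be as in the first part of Lemma~\ref{lem:start}. Put $G=6\nu$ and $\Lambda=\log(2/\varepsilon)$, and let $0<\lambda\le1/(480\,G^{3/2}\Lambda)$. Then $g_k\le\varepsilon g_0$ after at most $1+\sqrt{6G}\,\Lambda/\lambda$ iterations. For the largest admissible $\lambda$, this number is $O(\nu^2\log^2(1/\varepsilon))$.
\end{theorem}
\begin{proof}
Assumption A2 holds because $\lambda\le\frac12$. Suppose that $g_k>\varepsilon g_0$ and $\sum_{j<k}h_j\le\frac18$. For $j\le k$, we apply Lemma~\ref{lem:prop} to the first $j$ steps with $y=y_j$. Together with Lemma~\ref{lem:start}, it gives $\norm{y_j-x_j}_{x_j}\le10\,G$. This distance is at least one because $y_j\notin D$. Hence
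\[
 \lambda\le\alpha_j\le10\,G\lambda\le\tfrac12\qquad\text{and}\qquad h_j\le2\alpha_j^2\le20\,G\lambda\,\alpha_j .
\]
Theorem~\ref{thm:arc} shows $\sum_{j<k}\alpha_j\le\sqrt{6G}\,\Lambda$. We conclude that $k\le\sqrt{6G}\,\Lambda/\lambda$ and
\[
 \sum_{j\le k}h_j\le20\,G\lambda\bigl(\sqrt{6G}\,\Lambda+\tfrac12\bigr)\le60\,G^{3/2}\Lambda\lambda\le\tfrac18 .
\]
By induction, the bound on $k$ holds as long as $g_k>\varepsilon g_0$. \qed
\end{proof}

\section{Application to linear programming}\label{sec:LP}

We now take $Q=\{x\in\R^n\mid Ax=b,\ x\ge0\}$ with a strictly positive feasible point, $\phi(x)=-\sum_i\log x_i$, and $\nu=n$. Gradients are understood modulo the range of $A^{\mathsf T}$, and operations on vectors act componentwise. At the current iterate $x$, let $X=\operatorname{diag}(x)$, let $P$ be the orthogonal projector onto $\ker AX$, and put $v=PXc$. The step \eqref{eq:AS} reads
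\[
 x^+=x\,(\one-w)\qquad\text{with } w=tv,\quad\alpha=\norm{w}_2 .
\]

\subsection{Backward step control in closed form}

For any vector $e$ and any $y\in Q$, we have $|\ip{e,y-x}|\le\norm{Xe}_\infty(\psi(x,y)+n)$. The size of a backward error therefore satisfies
\begin{equation}\label{eq:inf}
 h\le\norm{Xe}_\infty .
\end{equation}
Since $tc=w/x$ modulo the range of $A^{\mathsf T}$, the backward error of Dikin's step is given by $Xe=-w^2/(\one-w)$. If we choose $t$ such that $\norm{w}_\infty=1/(4\sqrt K)$, then A2 holds, $h\le1/(12K)$, and $\alpha\ge1/(4\sqrt K)$. The bound of Theorem~\ref{thm:main} thus holds for this rule as well, although its steps can be longer by a factor $\sqrt n$.

\subsection{Exact solution in polynomial time}

By duality, linear programming reduces to the following problem \cite{Sch}: Given $A\in\mathbb Z^{m\times n}$ of rank $m$ and $b\in\mathbb Z^m$, find $x\ge0$ with $Ax=b$ or decide that none exists. Let the integer $U\ge2$ bound the absolute values of all subdeterminants of $(A,b)$. Hadamard's inequality provides such a $U$ with $\log U=O(L)$, where $L$ is the bit size of the input. We use the customary artificial problem
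\begin{equation}\label{eq:art}
 \min\ \xi\qquad\text{s.t.}\qquad Ax+\xi\,(b-UA\one)=b,\quad x\ge0,\quad\xi\ge0,
\end{equation}
with the interior starting point $(x,\xi)=(U\one,1)$.

\begin{theorem}\label{thm:LP}
Apply
\[
 K=\bigl\lceil96\,(2n+1)\log^2(6nU^2)\bigr\rceil=O(nL^2)
\]
iterations of Dikin's method with step length $1/(4\sqrt K)$ to \eqref{eq:art}. The system $Ax=b$, $x\ge0$ is solvable if and only if $\xi_K\le1/(3nU^2)$. In that case, every vertex of \eqref{eq:art} with $\xi\le\xi_K$ yields an exact solution.
\end{theorem}
\begin{proof}
Problem \eqref{eq:art} has an optimal vertex, and its objective is not constant because $A$ has full row rank. Thus A1 holds. The subdeterminants of its constraint matrix are at most $U+nU^2\le2nU^2$ in absolute value. By Cramer's rule, every vertex has $\xi=0$ or $\xi\ge1/(2nU^2)$. This proves the ``if'' part and the last statement.

Conversely, a solvable system has a basic solution $x^*$, and $x^*\le U\one$ by Cramer's rule. The point $(x^*,0)$ is optimal for \eqref{eq:art}, and its offset from the starting point is $\sum_ix_i^*/U\le n$. The barrier has $\nu=n+1$, so $\Gamma\le2n+1$. Theorem~\ref{thm:main} with $g_0=1$ gives $\xi_K\le1/(3nU^2)$. \qed
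\end{proof}

A vertex with $\xi\le\xi_K$ is obtained from the last iterate by the standard purification procedure in polynomially many operations \cite{Sch}.

Dikin's original choice $\alpha_k=1$ is also covered after a reformulation of polynomial size. We replace every variable of \eqref{eq:art} by the mean of $16K$ nonnegative copies and start all copies at the same value. By symmetry they remain equal, and a unit step in the enlarged problem is a step of length $1/(4\sqrt K)$ in \eqref{eq:art}.

\subsection{Power series steps}

Higher-order approximations of the trajectory were used in \cite{ARVK} and analyzed for the primal-dual method in \cite{MAR}. They have smaller backward errors and hence permit longer steps. We write the trajectory \eqref{eq:flow} through the current iterate as $x\,(\one-w(t))$. It is characterized by
\begin{equation}\label{eq:fix}
 w=tv-P\,\frac{w^2}{\one-w}.
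\end{equation}
Let $w_r(t)$ be the Taylor polynomial of $w(t)$ of degree $r\ge1$. Its coefficients follow recursively from \eqref{eq:fix} with one application of $P$ each, so a single matrix factorization suffices. The step of order $r$ is $x^+=x\,(\one-w_r(t))$.

\begin{theorem}\label{thm:series}
Run $K$ steps of order $r$ with $t\norm{v}_2=\frac1{64}K^{-1/(r+1)}$. Then $g_K\le\varepsilon g_0$ provided that
\[
 K\ge\bigl(222\sqrt\Gamma\,\log(2/\varepsilon)\bigr)^{1+1/r}.
\]
\end{theorem}
\begin{proof}
For complex $t$ with $|t|\norm{v}_2\le\frac18$, the right-hand side of \eqref{eq:fix} maps the complex ball $\norm{w}_2\le\frac14$ into itself, because $\frac18+\frac1{12}<\frac14$. It has Lipschitz constant at most $\frac79$ there. Hence $w(t)$ is holomorphic on this disc and bounded by $\frac14$.

Let $a=t\norm{v}_2\le\frac1{64}$ for the chosen real $t$. By Cauchy's estimate, the Taylor term of degree $j$ has norm at most $\frac14(8a)^j$. Summing these bounds gives
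\[
 \norm{w_r(t)-tv}_2\le\tfrac12a,\qquad\norm{w_r(t)-w(t)}_2\le\tfrac12(8a)^{r+1}.
\]
The first inequality shows $\norm{w_r(t)}_2\le\frac14$. Since $w_r(t)\in\ker AX$, it also shows
\[
 \sigma^2=t\ip{c,x-x^+}=\ip{tv,w_r(t)}\ge\tfrac12a^2 .
\]
Thus A2 holds. The backward error is the difference of the gradients at $x^+$ and at the exact point $x\,(\one-w(t))$. By \eqref{eq:inf} and the second inequality,
\[
 h\le\tfrac{16}9\norm{w_r(t)-w(t)}_\infty\le(8a)^{r+1}\le\frac1{8K},
\]
so A3 holds. Theorem~\ref{thm:arc} now applies with $\sum_{k<K}\sigma_k\ge K^{r/(r+1)}/(64\sqrt2)$, and $64\sqrt{12}<222$. \qed
\end{proof}

With $r$ of order $\log(nL)$, problem \eqref{eq:art} is solved in $O(\sqrt nL)$ iterations. This is the classical bound for path-following methods, attained here without any correction toward the central path.

\section{Conclusions}

Dikin's method is polynomial once its step length is inversely proportional to the square root of the number of iterations and its starting point has a polynomially bounded offset to a solution. This includes starting points near the central path, most points of a bounded feasible set, and the usual artificial starting point of linear programming. The reason is that the backward errors of the Euler steps remain summable over the whole arclength and are never amplified by more than a multiple of $\Gamma$. From a well-centered starting point, the worst-case number of iterations for general barriers lies between $\Omega(\nu)$ and $O(\nu\log^2(1/\varepsilon))$. We do not know whether the square of the logarithm is necessary, or whether linear programs admit a better dependence on $n$.

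\end{document}
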